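\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\G}{\mathrm{G}_2}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\wt}{\widetilde}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\hook}{\mathbin{\lrcorner}}
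\DeclareMathOperator{\Endr}{\mathscr{E}\mathit{nd}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{\bf A disappearing $\G$-instanton over a twisted connected sum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the count of $\G$-instantons with structure group $\mathrm{PU}(2)$ is not a deformation invariant of metrics with holonomy $\G$, even modulo $2$, and that no counterterms of the kind proposed by Donaldson and Segal can make it one. We construct a simply-connected twisted connected sum, a bundle without reducible connections, and a path of metrics with holonomy $\G$. At one end of the path the moduli space, enlarged by all singular and bubbled solutions, is a single smooth unobstructed instanton. At the other end it is empty. The main step is a converse to the gluing theorem of S\'a Earp and Walpuski for this bundle: every solution comes from a pair of holomorphic bundles of least energy over the building blocks.
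\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the deformation invariance of the $\G$-instanton number, which is the motivation for the constructions of S\'a Earp and Walpuski \cite{SW} and of Menet, Nordstr\"om and S\'a Earp \cite{MNS}. We show that invariance fails in the setting of \cite{MNS}, that of rank $2$ bundles over twisted connected sums, and that it cannot be restored by counting bubbled or singular solutions.

Let $X$ be a compact $7$-manifold with a torsion-free $\G$-structure $\phi$, and put $\psi=*\phi$. Let $E\to X$ be a Hermitian bundle of rank $2$. Throughout, connections are taken on the associated bundle with group $\mathrm{PU}(2)=\mathrm{SO}(3)$. A connection $A$ is a \emph{$\G$-instanton} if $F_A\wedge\psi=0$. It is \emph{irreducible and unobstructed} if the self-adjoint elliptic operator
\[
L_A(\xi,a)=\bigl(d_A^*a,\ d_A\xi+*(d_Aa\wedge\psi)\bigr)
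\]
is invertible. We normalise the inner product on $\mathfrak{su}(2)$ so that the form $\Delta(A):=-\langle F_A\wedge F_A\rangle$ represents
\[
\Delta(E):=4c_2(E)-c_1(E)^2 .
\]
An instanton satisfies $\Delta(A)\wedge\phi=|F_A|^2\,\mathrm{vol}$.

\subsection{Counting \texorpdfstring{$\G$}{G2}-instantons}

Donaldson and Thomas \cite{DT} proposed to count $\G$-instantons, by analogy with the Casson invariant. By the work of Tian \cite{Tian}, a sequence of instantons may acquire singularities and may bubble along an associative current. Donaldson and Segal \cite[\S6]{DS} argued that bubbling should occur in one-parameter families, and Walpuski \cite{W17} proved a gluing theorem in this direction. They suggested that an invariant might be obtained by adding counterterms, that is, weights attached to pairs formed by an instanton of lower energy and an associative cycle. Haydys and Walpuski proposed to define these weights by generalised Seiberg--Witten equations \cite{HW,Hay}. Joyce \cite[\S8]{J18} and Doan and Walpuski \cite{DW} pointed out difficulties with such weights, based on the expected transitions of associative submanifolds.

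The following notion covers the objects to which the weights would be attached.

\begin{defi}\label{def:ideal}
An \emph{ideal instanton} on $E$ is a pair $(A,P)$ such that, for some closed set $\Xi\subset X$ of finite $3$-dimensional Hausdorff measure:
\begin{enumerate}
\item $A$ is a $\G$-instanton on $E|_{X\setminus\Xi}$ with $F_A\in L^2$;
\item $P$ is an integer-rectifiable $3$-current of finite mass, supported in $\Xi$ and calibrated by $\phi$;
\item the current $\Theta:=\Delta(A)+4P$ is closed and represents $\Delta(E)$.
\end{enumerate}
Two ideal instantons are identified if the currents $P$ agree and the connections are gauge equivalent outside such a set.
\end{defi}

Limits of smooth instantons are ideal instantons \cite{Tian}. So are the pairs of Donaldson and Segal, because two $\mathrm{PU}(2)$-bundles over $X$ with the same $w_2$ are isomorphic outside a $3$-dimensional subcomplex.

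\subsection{Failure of invariance}

\begin{thm}\label{thm:main}
There exist a compact simply-connected $7$-manifold $X$, a rank $2$ Hermitian bundle $E\to X$ which admits no reducible connection, and a path $\{\phi_s:|s|\le s_0\}$ of torsion-free $\G$-structures with holonomy exactly $\G$, such that:
\begin{enumerate}
\item over $(X,\phi_{s_0})$ there is exactly one ideal instanton on $E$; it has $P=0$, and its connection is smooth, irreducible and unobstructed;
\item over $(X,\phi_{-s_0})$ there is no ideal instanton on $E$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:main}
Let $n(E,\phi)$ be any weighted count of ideal instantons, with values in $\Z$, $\mathbb{Q}$ or $\Z/2$, in which a smooth irreducible unobstructed instanton has weight $\pm1$. Whatever the other weights are, $n$ is not invariant under deformations of metrics with holonomy $\G$.
\end{cor}

Indeed $n(E,\phi_{s_0})=\pm1$ and $n(E,\phi_{-s_0})=0$. The same applies to the homology of any chain complex whose generators are attached to ideal instantons on $E$, with a single generator for an unobstructed one.

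Unobstructed instantons over compact manifolds with holonomy $\G$ have been constructed by gluing \cite{W13,W16,MNS}, but these constructions do not say whether the bundle carries other instantons. Wang \cite{Wang} determined the moduli space for pulled-back bundles over the product of a circle and a Calabi--Yau $3$-fold, where a Chern--Weil identity forces invariance under the circle. We also start from such identities. On a twisted connected sum, however, each half has its own circle, and the identities only show that the two halves exchange energy. Most of our work goes into ruling out this exchange.

\begin{rmk}
Our bundle has $w_2\ne0$, so Theorem \ref{thm:main} does not decide the case of $\mathrm{SU}(2)$-bundles. Nor does it exclude invariants of a different kind, such as generating functions defined up to a change of variables, in the spirit of \cite{J18}.
\end{rmk}

\subsection{Survey of the proof of Theorem \ref{thm:main}}

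\begin{itemize}
\item In Section \ref{sec:blocks} we match two building blocks along the Fermat quartic $S$. The block $Z_+$ is a blow-up of $\PP^3$, and $Z_-$ is the Kovalev--Lee block of complex conjugation. As $s$ changes sign, the K\"ahler class of $S\subset Z_+$ crosses the wall orthogonal to a class $c$ of square $-4$. Such walls go back to Donaldson \cite{D87}.

\item In Section \ref{sec:bundles} we classify the reflexive sheaves of least energy over both blocks. Over $Z_+$ they are Hartshorne--Serre bundles of exceptional fibres, and the moduli space over $S$ is $S$ itself. We take this way of building bundles from \cite{MNS}. The two Lagrangians are a line in $S$ and the real locus of $S$, which meet transversely in one point. Across the wall, the Chern classes of $E$ ask for less energy over $Z_+$ than any sheaf can have.

\item In Section \ref{sec:neck} we stretch the neck. A number $x_+\ge0$ measures the failure of an ideal instanton to be circle-invariant on the first half. In the limit, two energy inequalities give $x_+\le22/3$, while the periods of $S$ force $x_+\in8\Z$. So $x_+=0$, and Section \ref{sec:bundles} applies.

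\item In Section \ref{sec:proof} we show that the intersection point yields exactly one instanton.
\end{itemize}

\section{\texorpdfstring{$\G$}{G2}-manifolds via the Fermat quartic}\label{sec:blocks}

\subsection{Periods and lines}

Let $S=\{z_1^4+z_2^4+z_3^4=z_0^4\}\subset\PP^3$, with hyperplane class $h$. Let $\iota$ be complex conjugation. Its fixed set $\Sigma$ is a $2$-sphere. Let $\omega_J+i\omega_K$ be the real multiple of $dz_1\wedge dz_2/z_3^3$, in the chart $z_0=1$, whose integral over the positive octant $\Sigma_0\subset\Sigma$ is $\frac12$. Then $\iota^*\omega_J=\omega_J$ and $\iota^*\omega_K=-\omega_K$.

\begin{lem}\label{lem:periods}
We have $\int_\Sigma\omega_J=4$, and the classes $\frac12[\omega_J\pm\omega_K]$ are integral.
\end{lem}

\begin{proof}
The eight octants contribute equally to the first integral. Let $g_j$ multiply $z_j$ by $i$; it multiplies the holomorphic form by $i$. By Pham's theorem \cite{Pham}, $H_2(S\cap\C^3,\Z)$ is generated by the translates of $(1-g_1)(1-g_2)(1-g_3)\Sigma_0$ under $\langle g_1,g_2,g_3\rangle$. These cycles and a line generate $H_2(S,\Z)$. So all periods lie in $\frac12(1-i)^3\Z[i]=(1+i)\Z[i]$.
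\end{proof}

For $a^4=-1$ and $b^4=1$, the surface $S$ contains the line $L(a,b)=\{z_1=az_2,\ z_3=bz_0\}$. Two of these sixteen lines meet if and only if they share $a$ or $b$. The four lines with a given $a$, or a given $b$, form a plane section. Also $\iota L(a,b)=L(\bar a,\bar b)$. Put $\alpha=e^{\pi i/4}$ and $\beta=\alpha^3$, and define curves $\Gamma_j$ and weights $w_j$ as follows.
\[
\setlength{\arraycolsep}{3pt}
\begin{array}{c|ccccccccc}
j&1&2&3&4&5&6&7&8&9\\ \hline
\Gamma_j&L(\beta,-i)&L(\beta,1)&\Gamma_3&L(\bar\alpha,-1)&L(\bar\alpha,i)&L(\beta,-1)&L(\bar\beta,-1)&L(\alpha,1)&L(\bar\alpha,1)\\
w_j&2&1&0&-1&-2&-2&-3&-3&-4
\end{array}
\]
Here $\Gamma_3$ is a general curve linearly equivalent to the sum of the other eight lines $L(a,b)$, so that $\sum\Gamma_j\sim4h$. Curves of equal weight are disjoint. Set
\[
D=\sum w_j\Gamma_j,\qquad c=\Gamma_8+\Gamma_9-\Gamma_6-\Gamma_7,\qquad c'=c+2(\Gamma_7-\Gamma_9).
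\]

\begin{lem}\label{lem:lines}
\begin{enumerate}
\item $\Gamma_3$ is smooth and connected.
\item No non-empty sum of distinct lines $\Gamma_j$ is equivalent to a multiple of $h$.
\item $c^2=-4$ and $c\cdot h=c\cdot D=0$.
\item $\iota^*$ changes the sign of the classes $h,c,D$ and fixes $c'$.
\item $\Gamma_9$ meets $\Sigma$ in a single point $p_0$, transversely.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The class of $\Gamma_3$ has square $8$ and can be written as either of
\begin{gather*}
(h-\Gamma_7)+(h-\Gamma_8)+L(\beta,i)+L(\bar\alpha,-i),\\
(h-\Gamma_1)+(h-\Gamma_5)+L(\bar\beta,1)+L(\alpha,-1).
\end{gather*}
The pencils in brackets have no base points, and the two remaining pairs of lines are disjoint from each other. So the system has no base points and Bertini's theorem applies.

(ii) If the sum is equivalent to $mh$, it has $4m$ lines and each meets $m+2$ of the others. No four of our lines meet pairwise, which excludes $m=1$. The line $\Gamma_8$ meets only two others, which excludes $m=2$.

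(iii) The numbers $c\cdot\Gamma_j$ are $-1,1,0,-1,1,1,1,-1,-1$.

(iv) For a complex curve $C$ one has $\iota^*[C]=-[\iota C]$. This deals with $h$, $c$ and $c'$. The divisor $D-\iota D$ is the sum of the plane sections $a=\alpha$, $a=\beta$, $b=-i$, minus the sum of the plane sections $a=\bar\alpha$, $a=\bar\beta$, $b=i$.

(v) The only real point of $\Gamma_9$ is $(1:0:0:1)$. A real tangent vector to $\Gamma_9$ there is also tangent to the distinct line $\iota\Gamma_9$, hence is zero.
\end{proof}

\subsection{The block \texorpdfstring{$Z_+$}{Z+}}

We use a pencil with reducible base locus, as in \cite{CHNP1}. Blow up $\PP^3$ along $\Gamma_1,\dots,\Gamma_9$ in this order. At each stage the proper transform of $S$ is isomorphic to $S$, and the next curve is taken inside it. Call the result $Z_+$, with exceptional divisors $\wt\Gamma_j$ and hyperplane class $H$. The proper transform $S\sim4H-\sum\wt\Gamma_j$ is anticanonical. It is a fibre of the morphism $f:Z_+\to\PP^1$ given by the pencil of quartics with base locus $\sum\Gamma_j$. The cohomology of $Z_+$ is torsion-free.

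For $p\in\Gamma_9$, the fibre $\ell_p$ of the last blow-up is a section of $f$, with normal bundle $\cO\oplus\cO(-1)$. The class $\wt c=\wt\Gamma_8+\wt\Gamma_9-\wt\Gamma_6-\wt\Gamma_7+S$ satisfies $\wt c|_S=c$ and $\wt c\cdot\ell_p=0$.

\begin{prop}\label{prop:Zplus}
All fibres of $f$ are reduced and irreducible. For small rational $\delta>0$, the class
\[
\kappa=H+\delta\Bigl(5S-\sum w_j\wt\Gamma_j\Bigr)
\]
is ample, $\kappa\cdot\ell_p=\delta$, and every other section of $f$ has $\kappa$-degree at least $2\delta$.
\end{prop}

\begin{proof}
The base locus is reduced, so each quartic of the pencil is smooth at the general point of each $\Gamma_j$. Hence the fibres are the proper transforms of these quartics. If one of them factored, some factor would cut out on $S$ a sum of distinct lines $\Gamma_j$, contrary to Lemma \ref{lem:lines}(ii).

Near a point of $S\subset\PP^3$, write $S=\{u=0\}$, and let $\Gamma_{j_r}=\{u=g_r=0\}$, with $j_1<\dots<j_m$, be the curves through that point. The ideal $(u,g_1\cdots g_r)$ pulls back to $\cO(-\wt\Gamma_{j_1}-\dots-\wt\Gamma_{j_r})$, which is therefore relatively nef over $\PP^3$. Some positive combination of these $m$ classes is relatively ample, since $Z_+$ is an iterated blow-up, and hence every positive combination is. The numbers $5+w_{j_r}$ are positive and strictly decreasing. So $5S-\sum w_j\wt\Gamma_j$ is relatively ample, and $\kappa$ is ample for $\delta\le\delta_0$, say.

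It follows that a curve $W$ with $H\cdot W\ge1$ has $\kappa\cdot W\ge1-\delta/\delta_0$, which exceeds $2\delta$ for small $\delta$. A section with $H\cdot W=0$ meets $S$ at some point $p$. The only contracted curve through that point is the fibre over $p$ of the last blow-up whose centre $\Gamma_j$ contains $p$. Its degree is $\delta(5+w_j)$.
\end{proof}

Put $\kappa_s=\kappa-s\wt c$, so that $\kappa_s|_S\cdot c=4s$. Fix $s_0>0$ so small that, for $|s|\le s_0$,
\begin{equation}\label{eq:s0}
\kappa_s-\tfrac23\kappa\ \text{is ample},\qquad \kappa_s\cdot W>4s_0\ \text{ for every curve } W\subset Z_+ .
\end{equation}
Let $\omega_I=\omega_I(s)$ be the Ricci-flat K\"ahler form on $S$ in a positive multiple of $\kappa_s|_S$ with $\omega_I^2=\omega_J^2$. Then $(\omega_I,\omega_J,\omega_K)$ is a hyper-K\"ahler triple, and $\iota^*\omega_I=-\omega_I$ by Lemma \ref{lem:lines}(iv) and uniqueness.

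Let $Z$ be a projective $3$-fold with a smooth anticanonical K3 divisor $S$ of trivial normal bundle. Given a $3$-form with a simple pole along $S$, every K\"ahler class of $Z$ restricts to the class of an exponentially asymptotically cylindrical (ACyl) Calabi--Yau metric on $Z\setminus S$ with the corresponding volume form \cite[Theorem D]{HHN}. The scale of the $3$-form fixes the length of the circle at infinity. We obtain on $V_+=Z_+\setminus S$ a structure $(\omega_+,\Omega_+)$, with $[\omega_+]$ a positive multiple of $\kappa_s$, asymptotic as $t\to+\infty$ to
\[
\omega_I+d\theta_-\wedge dt,\qquad (d\theta_-+i\,dt)\wedge(\omega_J+i\omega_K),\qquad\theta_-\in\R/\Z .
\]

\subsection{The block \texorpdfstring{$Z_-$}{Z-}}

Give $S$ the complex structure $J=J(s)$ with K\"ahler form $\omega_J$. Then $\iota$ is a non-symplectic holomorphic involution with fixed curve $\Sigma$, and we follow Kovalev and Lee \cite{KL}. Let $\zeta>0$, and compactify the cylinder $\mathscr{C}=\R\times\R/\zeta\Z$, with coordinates $(t,\theta_+)$, to $\PP^1$. Let $\pi:\wt Z\to S\times\PP^1$ be the blow-up of the two fixed curves of $(\iota,-1)$, with exceptional divisor $\wt R=\wt R_1+\wt R_2$. Let $q:\wt Z\to Z_-$ be the quotient by the involution, with branch divisor $R$. The two fibres at infinity map to one anticanonical divisor $S\subset Z_-$.

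Define a nef class $k$ on $Z_-$ by $q^*k=\pi^*[\omega_J]$. For small $\varepsilon>0$, the class $k+S-\varepsilon R$ is K\"ahler for all $|s|\le s_0$. It gives an ACyl structure on $V_-=Z_-\setminus S$, with
\[
\Omega_-=-(dt+i\,d\theta_+)\wedge(\omega_K+i\omega_I),
\]
and with $\omega_-$ asymptotic to the orbifold metric $\omega_0=\omega_J+dt\wedge d\theta_+$. We parametrise the end by $t\le-1$.

A closed form on $V_\pm$ which is exponentially asymptotic to a form pulled back from $S$ defines a class on $Z_\pm$: cut off a decaying primitive of the difference. A \emph{base form} on $V_\pm$ is a form
\[
\eta_+=g(t)\,d\theta_-\wedge dt,\qquad\text{respectively}\qquad\eta_-=g(t)\,dt\wedge d\theta_+,
\]
supported on the end, such that $0\le g\le1$, the function $1-g$ decays exponentially, and $|\eta_\pm|\le1$ in the Calabi--Yau metric. Base forms always exist. On $V_-$ we need an efficient one.

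\begin{prop}\label{prop:metric}
Fix $s$ and $\zeta$. For small $\varepsilon$ there is a base form $\eta_-$ with $[\omega_--\eta_-]=k-\varepsilon R+mS$ and $|m|\le3\zeta$.
\end{prop}

\begin{proof}
Constants in this proof are independent of $\varepsilon$. Let $\eta$ be a smooth form on $\mathscr{C}/{\pm1}$ which equals $dt\wedge d\theta_+$ for $|t|\ge1$ and has the same integral $\zeta$ over $|t|\le1$. Write $[\omega_--\eta]=k-\varepsilon R+m_0S$. Since $\omega_-^3=\omega_0^3$ and the two metrics give the fibres equal volume, $\int(\omega_--\eta)^3=0$. Since $k^3=k^2R=0$ and $RS=S^2=0$, this gives $m_0=O(\varepsilon^2)$. Let $\sigma_j$ be the $C^{0,1/2}$-norm of $\omega_--\omega_0$ on $j\le|t|\le j+1$. It suffices to prove that
\begin{equation}\label{eq:sigma}
\sum_{j\ge1}\sigma_j\to0\quad\text{as }\varepsilon\to0,
\end{equation}
for then we can choose $\eta_-$ with $0\le\int(\eta-\eta_-)\le2\zeta$.

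\emph{The potential.} View $\omega_-$ as a closed positive current on $S\times\mathscr{C}$. The $\omega_0$-trace of $\omega_--\omega_0$ is non-negative, by the inequality of arithmetic and geometric means, and its integral is a fixed multiple of $m_0$. Choose $u$ so that $\ddb u$ has the same trace. Its mean $\bar u(t)$ over the slices is found by integrating twice, and $u-\bar u$ by the Green operator on functions of mean zero, whose kernel decays exponentially. The current $\omega_--\omega_0-\ddb u$ is closed, primitive and of type $(1,1)$, hence harmonic. It decays at both ends, so it vanishes. Thus $\omega_-=\omega_0+\ddb u$, where $u$ is subharmonic, $\bar u$ is convex, and
\[
\int\bar u''+\|u-\bar u\|_{L^1(S\times\mathscr{C})}\le C\varepsilon^2 .
\]
Let $r$ be the distance to the fixed curves. By the Poincar\'e--Lelong formula, $u$ differs near them from a fixed multiple of $\varepsilon\log r$ by a bounded function.

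\emph{The uniform estimate.} Fix $t_0$ and let $l(t)$ be a supporting affine function of $\bar u$ at $t_0$. It is pluriharmonic. The mean value inequality gives $u-l\le C\varepsilon^2$ for $|t-t_0|\le1$.

For the lower bound we use B\l ocki's argument \cite{Bl}. Fix a function $v_0\le0$, supported in $|t|\le\frac14$ and smooth off the fixed curves, with $v_0=\log r+O(1)$ near them and $\ddb v_0\ge-C\omega_0$. Put $U=u-l-C_0\varepsilon v_0$, with $C_0$ so large that $U\to+\infty$ at the fixed curves. Then $U$ is bounded below, and its negative part has integral at most $C\varepsilon^2$.

Let $a>0$ be small and suppose $\inf U<-2a$. Take a unit coordinate ball centred at a point where $U<\inf U+a/4$. Let $K$ be the set of points where $U+a|y|^2$ has a supporting affine function of slope less than $a/4$. The gradient maps $K$ onto a ball of radius $a/4$, so
\[
\int_K\det D^2(U+a|y|^2)\ge a^6/C .
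\]
On $K$ we have $U<-a$ and $\ddb U\ge-Ca\,\omega_0$, so $\omega_-\ge\frac12\omega_0$. The equation $\omega_-^3=\omega_0^3$ then gives $\omega_-\le4\omega_0$. Hence the non-negative matrix $D^2(U+a|y|^2)$ has bounded trace on $K$. So $K$ has volume at least $a^6/C$, and $a^7\le C\varepsilon^2$.

\emph{Conclusion.} We have shown that $u-l\to0$ on $\{|t-t_0|\le1,\ |t|\ge\frac14\}$, uniformly in $t_0$. By Savin's theorem \cite{Sav}, a solution of the Monge--Amp\`ere equation which is $C^0$-close to a smooth solution is close to it in $C^{2,1/2}$ on smaller sets. So $\omega_-\to\omega_0$ in $C^{0,1/2}$, uniformly on $|t|\ge\frac12$. There the equation expresses the Laplacian of $u$, and so also $\bar u''$, by terms at least quadratic in $\ddb u$. Summing the interior estimates for $u-\bar u$ gives
\[
\sum\sigma_j\le C\|u-\bar u\|_{L^1}+o(1)+C\sum\sigma_j^2 .
\]
The sum is finite and $\sup\sigma_j\to0$, so \eqref{eq:sigma} follows.
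\end{proof}

\subsection{The twisted connected sum}\label{sec:tcs}

Let $X_\pm=S^1_{\theta_\pm}\times V_\pm$, with the $\G$-structure $d\theta_\pm\wedge\omega_\pm+\re\Omega_\pm$. Here $\theta_+$ has period $\zeta$ and $\theta_-$ has period $1$. Both ends are modelled on $\R\times N$, where $N=T^2\times S$, with the form
\begin{equation}\label{eq:neck}
d\theta_+\wedge d\theta_-\wedge dt+d\theta_+\wedge\omega_I+d\theta_-\wedge\omega_J-dt\wedge\omega_K .
\end{equation}
After shifting $t$, we join them along a neck $[0,2T]\times N$ to form $X$. Put $\rho=\min(t,2T-t)$ on the neck and $\rho=0$ elsewhere. On $X_\pm$ we write $\rho$ for the distance along the end.

Cutting off the decaying terms at $t=T$ gives a closed $\G$-structure on $X$. For large $T$ it differs from a torsion-free one, $\phi_{s,T}$, by an exact form of size $O(e^{-\lambda T})$ \cite[Theorem 5.34]{Kov}; see also \cite[Theorem 3.12]{CHNP2}. The lengths of the circles play no role in this, and by elliptic regularity the estimate holds in every $C^j$. Here and below, $\lambda>0$ is a small constant independent of $T$.

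Each $Z_\pm$ is simply-connected and contains a rational curve meeting $S$ once. So $V_\pm$ and $X$ are simply-connected, and $\phi_{s,T}$ has holonomy $\G$ \cite[Proposition 10.2.2]{J00}. The blocks $Z_-$ form a smooth family in $s$, which we trivialise by diffeomorphisms equal to the identity on the end. The Calabi--Yau structures depend continuously on $s$, by the implicit function theorem and uniqueness \cite[Theorem E]{HHN}. The final perturbation is a contraction with uniform constants (cf.\ \cite{Nor}). Hence, for each large $T$, the $\phi_{s,T}$ form a path on a fixed manifold.

\section{Bundles of least energy over the building blocks}\label{sec:bundles}

From now on $s=\pm s_0$. We put $c_s=\pm c$ and $\wt c_s=\pm\wt c$ accordingly, so that $\kappa_s|_S\cdot c_s=4s_0$.

\subsection{The moduli space of stable bundles on \texorpdfstring{$S$}{S}}

Let $\cM$ be the moduli space of anti-self-dual (ASD) $\mathrm{PU}(2)$-connections on $S$ with $w_2=c\bmod2$ and $\Delta=8$. The following is the analogue of the description in \cite[\S4.2]{MNS}.

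\begin{prop}\label{prop:M}
There is no ASD connection on $S$ with $w_2=c\bmod 2$ and $\Delta<8$. All points of $\cM$ have trivial stabiliser. The non-split extensions
\[
0\to\cO_S\to\cG_p\to\cI_p(c_s)\to0,\qquad p\in S,
\]
define a diffeomorphism $S\to\cM$ which commutes with $\iota$.
\end{prop}

\begin{proof}
ASD connections correspond to polystable bundles $\cG$ with $c_1=c_s$ \cite[Chapter 6]{DK}. We have $\Delta=4c_2+4$ and $\chi(\cG)=2-c_2$. By \eqref{eq:s0} neither $c$ nor $-c$ is effective, so $\cO(\pm c)$ has no cohomology.

Suppose $\Delta\le8$. The slope is positive, so $H^2(\cG)=0$ and $\cG$ has a section. By \eqref{eq:s0} and semistability, the section does not vanish on a curve. The quotient is a subsheaf of $\cO(c_s)$, so $h^0(\cG)=1$. Hence $c_2=1$ and $\cG$ is an extension as stated.

Conversely, $\Ext^1(\cI_p(c_s),\cO)=\C$, and the non-split extension is locally free because $H^0(\cO(c_s))=0$. A line bundle mapping non-trivially to $\cO$ or to $\cI_p(c_s)$ has degree at most $0$, by \eqref{eq:s0}. So $\cG_p$ is stable. As $S$ is simply-connected, its stabiliser in the $\mathrm{PU}(2)$ gauge group is trivial. The unique section recovers $p$. Thus $p\mapsto\cG_p$ is a holomorphic bijection of complex manifolds, hence an isomorphism. Finally, $\iota^*\overline{\cG_p}\simeq\cG_{\iota p}$.
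\end{proof}

We identify $\cM$ with $S$. A rank $2$ reflexive sheaf $\cE$ on $Z_\pm$ is \emph{asymptotic to $p\in\cM$} if it is locally free near $S$ and $\cE|_S$ is a stable bundle corresponding to $p$. As in \cite{MNS}, a bundle $\cE$ is \emph{inelastic} if $H^1(\Endr_0\cE(-S))=0$. By Serre duality this means $H^2(\Endr_0\cE)=0$.

\subsection{Construction of \texorpdfstring{$E_+$ over $Z_+$}{E+ over Z+}}

The line bundles $\cO(\pm\wt c)$ have no cohomology on any fibre of $f$. Indeed they are non-trivial of $\kappa$-degree zero on an integral surface with trivial dualising sheaf, and their Euler characteristic vanishes. So $\cL=\cO(\wt c-S)$ and $\cL^*$ have no cohomology on $Z_+$. Moreover $\cL|_{\ell_p}=\cO(-1)$ is the determinant of the normal bundle. The Hartshorne--Serre correspondence \cite[Theorem 1]{Arr} gives, for each $p\in\Gamma_9$, a unique non-split extension
\begin{equation}\label{eq:HS}
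0\to\cO\to E_{+,p}\to\cI_{\ell_p}\otimes\cL\to0,
\end{equation}
and it is locally free. For $s=s_0$ it is asymptotic to $p$. We write $E_+=E_{+,p_0}$.

\begin{lem}\label{lem:defplus}
The bundle $E_+$ is inelastic. For $s=s_0$, restriction maps $H^1(\Endr_0E_+)$ isomorphically onto $T_{p_0}\Gamma_9\subset T_{p_0}\cM$.
\end{lem}

\begin{proof}
Write $\ell=\ell_{p_0}$. By \eqref{eq:HS}, the only cohomology of $E_+$ is $H^0=\C$, and $E_+^*=E_+\otimes\cL^*$ has none. Tensoring \eqref{eq:HS} with $E_+^*$ gives $H^j(\Endr E_+)=H^j(\cI_\ell\otimes E_+)$. For $j\ge1$ this equals $H^{j-1}(E_+|_\ell)$, and $E_+|_\ell=\cO\oplus\cO(-1)$. So $H^2=0$ and $H^1=\C$. The family $E_{+,p}$ identifies the image.
\end{proof}

\begin{prop}\label{prop:minplus}
Let $\cE$ be a reflexive sheaf on $Z_+$, asymptotic to a point of $\cM$, with $c_1(\cE)\equiv\wt c$ modulo $2$ and $S$. Then
\[
\kappa_s\cdot\bigl(\Delta(\cE)-\Delta(E_+)\bigr)\ge8(s_0-s).
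\]
If $s=s_0$ and equality holds, then $\cE$ is a twist of some $E_{+,p}$ by a line bundle.
\end{prop}

\begin{proof}
Twist so that $c_1(\cE)=\wt c_s+jS$. Then $\cE|_S=\cG_p$ has $h^0=1$ and no higher cohomology, so $f_*\cE$ is a line bundle. Choose $j$ so that it is trivial. The resulting section of $\cE$ vanishes on $S$ only at $p$. A divisor in its zero set would be disjoint from $S$, hence a sum of fibres by Proposition \ref{prop:Zplus}. This is impossible since $H^0(\cE(-S))=0$. So we have
\[
0\to\cO\to\cE\to\cI_W(\wt c_s+jS)\to0,
\]
where $W$ is a curve without isolated or embedded points, since $\cE$ is reflexive. As $W\cdot S=1$, it is the union of a section $W_0$ and a curve $W'$ supported in fibres. Let $m$ be the number of components of $W'$, counted with multiplicity.

The extension class gives a section of $\omega_W(S-\wt c_s-jS)$ which is generically non-zero along $W_0$. Some non-zero section of $f^*\cO(m)$ vanishes on the scheme $W'$. The product of the two is annihilated by $\cI_{W_0}$, so it is a non-zero section of $\omega_{W_0}((1+m-j)S-\wt c_s)$. Since $W_0\simeq\PP^1$, we obtain
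\[
j\le m-1-\wt c_s\cdot W_0 .
\]
Now $\Delta(\cE)+\wt c^{\,2}=4W-2j\,\wt c_s\cdot S$ and $\kappa_s+2s_0\wt c_s=\kappa_{-s}$. Therefore
\[
\kappa_s\cdot(\Delta(\cE)+\wt c^{\,2})\ \ge\ 8s_0+4\kappa_{-s}\cdot W_0+4(\kappa_s\cdot W'-2s_0m)\ \ge\ 8s_0+4\delta,
\]
by \eqref{eq:s0} and Proposition \ref{prop:Zplus}. Equality forces $W'=\emptyset$, $W_0=\ell_p$ and $j=-1$. On the other hand, $\kappa_s\cdot(\Delta(E_+)+\wt c^{\,2})=8s+4\delta$.
\end{proof}

\subsection{Construction of \texorpdfstring{$E_-$ over $Z_-$}{E- over Z-}}

In this subsection $s=s_0$. Let $p\in\Sigma$. Then $\iota$ has a unique lift to the $\mathrm{PU}(2)$-bundle which preserves the ASD connection $p$. The lift comes from the real structure of $\cG_p$, which is defined by real data. Over $\Sigma$ the real points of $\cG_p$ form a plane bundle. It has a section with a single transverse zero, so its Euler number is $\pm1$. Conjugation acts on $\mathfrak{su}(2)$ as a rotation by $\pi$, whose $(-1)$-eigenspace consists of the imaginary symmetric matrices. So the $(-1)$-eigenbundle over $\Sigma$ has Euler number $\pm2$.

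The class $c'$ is $\iota$-invariant, hence of type $(1,1)$ for $J$. Let $\cG'_p$ be the $J$-holomorphic stable bundle with $c_1=c'$ which corresponds to $p$. It is simple, so $\iota$ lifts to an involution of $\cG'_p$. By the previous paragraph, its eigenbundles satisfy
\[
\cG'_p|_\Sigma=\Lambda_1\oplus\Lambda_2,\qquad\deg\Lambda_1-\deg\Lambda_2=2,
\]
for a suitable numbering. Choose the lift which acts trivially on $\Lambda_1$. For $a,b\in\{1,2\}$ define a bundle on $\wt Z$ by
\[
\wt E_{ab}=\ker\bigl(\pi^*\cG'_p\to\Lambda_a|_{\wt R_1}\oplus\Lambda_b|_{\wt R_2}\bigr).
\]
If $\ell'_j$ is a fibre of $\wt R_j\to\Sigma$, the formula for an elementary modification gives
\begin{equation}\label{eq:ab}
\Delta(\wt E_{ab})=\pi^*\Delta(\cG'_p)-\wt R^2-4(-1)^a\ell_1'-4(-1)^b\ell_2' .
\end{equation}
The involution acts trivially on $\wt E_{22}|_{\wt R}$, so $\wt E_{22}=q^*E_{-,p}$ for a bundle $E_{-,p}\to Z_-$ asymptotic to $p$. We write $E_-=E_{-,p_0}$. By \eqref{eq:ab} and Lemma \ref{lem:periods},
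\begin{equation}\label{eq:four}
k\cdot\Delta(E_-)=\int_\Sigma\omega_J=4 .
\end{equation}

\begin{lem}\label{lem:defminus}
The bundle $E_-$ is inelastic, and restriction maps $H^1(\Endr_0E_-)$ isomorphically onto $T_{p_0}\Sigma$.
\end{lem}

\begin{proof}
Locally over the fixed curves, $\Endr_0\wt E_{22}=\cO\oplus\cO(\wt R)\oplus\cO(-\wt R)$. So its higher direct images under $\pi$ vanish, and its direct image is the kernel of the map from $\Endr_0\cG'_{p_0}$ onto $\Lambda_1^*\otimes\Lambda_2$ over the two fixed curves. The involution acts on this quotient by $-1$. Taking invariants gives $H^j(Z_-,\Endr_0E_-)=H^j(S,\Endr_0\cG'_{p_0})^\iota$. This is zero for $j=2$, and is $(T_{p_0}\cM)^\iota=T_{p_0}\Sigma$ for $j=1$.
\end{proof}

\begin{prop}\label{prop:minminus}
Let $\cE$ be a reflexive sheaf on $Z_-$, asymptotic to $p\in\cM$, with $c_1(\cE)\equiv c_1(E_-)$ modulo $2$ and $S$. Then $k\cdot\Delta(\cE)\ge4$. If equality holds, then $p\in\Sigma$ and $R\cdot\Delta(\cE)\le R\cdot\Delta(E_-)$. If this too is an equality, then $\cE$ is a twist of $E_{-,p}$.
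\end{prop}

\begin{proof}
The degree of $q^*\cE$ on $\ell'_j$ is odd. Twist by multiples of the $\wt R_j$ to obtain a sheaf $\wt\cE$ of degree $-1$ on both. Put $\cG=(\pi_*\wt\cE)^{**}$. It is stable on the general fibre $S\times\{z\}$.

We first claim that $[\omega_J]\cdot\Delta(\cG)\ge0$, with equality only if a twist of $\cG$ is pulled back by $\mathrm{pr}:S\times\PP^1\to S$. Twist so that $\cG$ has splitting type $(a,0)$, with $a\ge0$, on the general fibre of $\mathrm{pr}$. If $a>0$, then $\cG$ has a subsheaf $M_1\boxtimes\cO(a)$ with quotient $\cI_W\otimes M_2$, where the $M_j$ are line bundles on $S$ and $W$ has codimension at least $2$. Stability gives
\[
[\omega_J]\cdot\Delta(\cG)=4[\omega_J]\cdot W+2a(\deg M_2-\deg M_1)>0 .
\]
If $a=0$, then by Grothendieck--Riemann--Roch $\frac14\mathrm{pr}_*\Delta(\cG)$ is the first Chern class of the torsion sheaf $R^1\mathrm{pr}_*\cG(-1)$. This is the effective divisor of jumping lines. If it is zero, then $\mathrm{pr}^*\mathrm{pr}_*\cG\to\cG$ is a map of reflexive sheaves which is an isomorphism in codimension one, hence everywhere. This proves the claim.

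Next let $C\subset S$ be a general curve in a very ample multiple of $[\omega_J]$. Restrict $\cG$ to $C\times\PP^1$, and $\wt\cE$ to its preimage, which is a blow-up in $2\,C\cdot\Sigma$ points. Both restrictions are locally free. By Riemann--Roch on these surfaces, each point contributes $1+4l$ to $\Delta(\wt\cE)-\Delta(\cG)$. Here $l$ is the sum of the lengths of $\cG/\pi_*\wt\cE$ and $R^1\pi_*\wt\cE$, computed on the surfaces. Therefore
\[
2k\cdot\Delta(\cE)\ge[\omega_J]\cdot\Delta(\cG)+2[\omega_J]\cdot\Sigma\ge8 .
\]

Suppose equality holds. Then $\cG$ is a twist of a pull-back. It is equivariant, so $p\in\Sigma$. Also $l=0$ for general $C$. Hence $\pi^*\cG\subset\wt\cE$, and $\wt\cE$ is $\cO\oplus\cO(-1)$ on the general $\ell'_j$. The determinant of the inclusion vanishes simply along $\wt R$. On the general $\ell_j'$, the kernel of the restricted map $\cO^2\to\cO\oplus\cO(-1)$ is thus a constant line. By equivariance it is $\Lambda_1$ or $\Lambda_2$. So $\wt\cE$ is a twist of some $\wt E_{ab}$ in codimension one, hence everywhere. The remaining assertions follow from \eqref{eq:ab}, since $\wt R\cdot\ell'_j=-1$.
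\end{proof}

\subsection{The bundle over \texorpdfstring{$X$}{X}}

For $s=s_0$, the bundles $E_+(\wt\Gamma_7-\wt\Gamma_9)$ and $E_-$ restrict to the same Hermitian bundle on $S$, with $c_1=c'$ and ASD connection $p_0$. They glue to a bundle $E\to X$. We use this smooth bundle for all $s$.

\begin{lem}\label{lem:irred}
The bundle $E$ admits no reducible connection.
\end{lem}

\begin{proof}
As $X$ is simply-connected, such a connection would give $\xi\in H^2(X,\Z)$ with $\xi|_S\equiv c\bmod2$ and $(\xi|_S)^2=-8$. The class $\xi|_S$ extends to both $Z_\pm$, which have $h^{2,0}=0$. So it is orthogonal to $\omega_I$, $\omega_J$ and $\omega_K$. It then defines a reducible point of $\cM$, contrary to Proposition \ref{prop:M}.
\end{proof}

Fix connections on $E_\pm|_{V_\pm}$ which on the ends are pulled back from one connection on $S$. They glue to a reference connection $A^0$ on $E$. For base forms $\eta_\pm$ put
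\[
C_\pm=\int_{V_\pm}\Delta(A^0)\wedge(\omega_\pm-\eta_\pm)=[\omega_\pm-\eta_\pm]\cdot\Delta(E_\pm).
\]
The constant $C_+$ does not depend on $\zeta$ or $\varepsilon$. By Proposition \ref{prop:metric} and \eqref{eq:four}, we can arrange $C_-\le4+24\zeta+O(\varepsilon)$. We now fix first $\zeta$ and then $\varepsilon$ so that, for both values $s=\pm s_0$,
\begin{equation}\label{eq:C}
\zeta C_+\le1,\qquad C_-\le5 .
\end{equation}

\section{Ideal instantons over a long neck}\label{sec:neck}

\subsection{Local compactness}

For an ideal instanton put $\mu=\Theta\wedge\phi$. This is a positive measure, and $\Theta=-\langle F\wedge F\rangle\mu$ for a measurable $F$ of unit norm with values in $\mathfrak g_2\otimes\mathfrak{su}(2)$. Along $P$, one takes for $F$ an ASD form on the normal space. For a vector field $v$ define the measure $n(v)=|v\hook F|^2\mu$. For orthonormal $u,v$ we have
\begin{equation}\label{eq:alg}
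\Theta\wedge\bigl(\phi-v^\flat\wedge(v\hook\phi)\bigr)=2n(v),\qquad\Theta\wedge(v\hook\psi)=0,\qquad n(u\times v)\le2n(u)+2n(v).
\end{equation}
The first two identities follow by contracting $v$ into the vanishing $8$-forms $\Theta\wedge v^\flat\wedge\phi$ and $\Theta\wedge\psi$, using $F\wedge\phi=-*F$ and $F\wedge\psi=0$. The inequality holds because $\mathfrak g_2$ acts by derivations of the cross product.

\begin{lem}\label{lem:compact}
Consider ideal instantons $(A_n,P_n)$ with locally bounded mass over an open set, on which the torsion-free structures converge smoothly. After passing to a subsequence, $\Theta_n\to\Theta$ and $\mu_n\to\mu$ weakly. The set $\Xi$ where $\mu$ has positive $3$-dimensional density is closed and has locally finite $\mathcal H^3$-measure. On each compact set disjoint from $\Xi$, eventually $P_n=0$ and $A_n$ extends smoothly. Off $\Xi$, the $A_n$ converge locally smoothly modulo gauge to an instanton $A$ with $|F_A|^2\le\mu$.

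If $v$ is a parallel field of the limit structure and $n(v)\to0$, then $v\hook\Theta=0$, $v\hook F_A=0$, and $\Theta$, $\mu$, $\Xi$ are invariant under $v$.
\end{lem}

\begin{proof}
Since $\Theta_n$ and $\phi$ are closed, $\int\Theta_n\wedge\cL_v\phi=0$ for every compactly supported $v$. By \eqref{eq:alg}, the skew part of $\nabla v$ contributes nothing. The symmetric part, with eigenvalues $a_j$ and eigenvectors $v_j$, contributes $\sum a_j(\mu_n-2n(v_j))$. This is the stationarity identity, so Price's monotonicity formula \cite{Price} holds for $r^{-3}\mu_n(B_r)$.

Suppose this ratio is small on some ball. Then $P_n$, whose density is at least $1$ almost everywhere, vanishes on the half ball. There $A_n$ is a stationary Yang--Mills connection of small energy, smooth outside a closed set of finite $\mathcal H^3$-measure. By the theorem of Tao and Tian \cite[Theorem 1.1]{TT}, it extends smoothly over a smaller ball after a gauge transformation, with bounds on all derivatives. The usual covering argument \cite[\S3]{Tian} now gives the first part.

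For the second part, $v\hook\Theta=0$ by the Cauchy--Schwarz inequality. Since $\Theta$ is closed, it is invariant.
\end{proof}

\subsection{Exchange of energy between the two halves}

For the rest of this section, $(A_n,P_n)$ is a sequence of ideal instantons on $E$ over $(X,\phi_{s,T_n})$, with $T_n\to\infty$. We pass to subsequences freely and often omit $n$. Write $n_\pm=n(\partial_{\theta_\pm})$.

A \emph{cut} is a sequence $\tau\in[0,2T]$ with $\rho(\tau)\to\infty$. Given a cut, let $\chi_++\chi_-=1$ be a partition of unity, depending only on $t$, with $\chi_+=1$ to the left of $\tau-1$ and $\chi_+=0$ to the right of $\tau+1$. Cut off the decaying primitives in $\omega_\pm$ and $\Omega_\pm$ at $\rho=\rho(\tau)/2$, keeping the same notation. The forms remain closed, and are translation-invariant beyond that point. Define
\[
x_\pm=\int_X\chi_\pm\,\Theta\wedge\re\Omega_\pm,\qquad e_\pm=\Theta\wedge(\phi-d\theta_\pm\wedge\eta_\pm).
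\]
Replacing $\phi_{s,T}$ by the truncated structure causes errors bounded by
\begin{equation}\label{eq:err}
C\int_X e^{-\lambda\max(\rho,\,\rho(\tau)/2)}\,d\mu .
\end{equation}
The total mass is $\mu(X)=\int\Delta(A^0)\wedge\phi=O(T)$, so \eqref{eq:err} is $o(1)$ when $\tau=T$. It is $o(1)$ for every cut once the unit slabs $[t,t+1]\times N$ and the set $\{\rho=0\}$ are known to have bounded mass.

\begin{prop}\label{prop:exchange}
These masses are uniformly bounded, and so is the integral of $n_++n_-$ over the neck. For every cut, $e_\pm\ge n_\pm$ on the support of $\chi_\pm$ up to an error of total mass $o(1)$, and
\begin{gather}
x_\pm=2\int\chi_\pm n_\pm+o(1),\label{eq:x}\\
\int\chi_+e_+=x_+-x_-+\zeta C_++o(1),\qquad\int\chi_-e_-=x_--x_++C_-+o(1).\label{eq:exchange}
\end{gather}
In particular $x_+\le22/3+o(1)$.
\end{prop}

\begin{proof}
Take first $\tau=T$. Equation \eqref{eq:x} is the first identity in \eqref{eq:alg}. Near the cut, $\re\Omega_\mp-d\theta_\pm\wedge\omega_\pm$ is a multiple of $dt$. So the forms
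\[
\chi_\pm\,d\theta_\pm\wedge(\omega_\pm-\eta_\pm)+\chi_\mp\re\Omega_\mp
\]
are closed on $X$, and they have the same pairing with $\Theta$ as with $\Delta(A^0)$. Now $\Delta(A^0)\wedge\Omega_\mp=0$, because it is pulled back from a $6$-manifold. Thus
\[
\int\chi_+\Theta\wedge d\theta_+\wedge(\omega_+-\eta_+)+x_-=\zeta C_++o(1),
\]
and similarly with the signs exchanged. Adding $x_\pm$ gives \eqref{eq:exchange}.

The form $d\theta_\pm\wedge\eta_\pm$ is decomposable, has norm at most $1$, and has kernel $TS$ where it is non-zero. So $\Theta\wedge d\theta_\pm\wedge\eta_\pm\le|F|_{TS}|^2\mu$. This gives $e_\pm\ge n_\pm$. On the neck it also gives $n_++n_-\le2e_\pm+O(e^{-\lambda\rho})\mu$. By \eqref{eq:C}, \eqref{eq:x} and \eqref{eq:exchange},
\[
x_-\le\tfrac12x_++1+o(1),\qquad x_+\le\tfrac12x_-+5+o(1),
\]
whence $x_+\le22/3+o(1)$.

The sum of the two identities \eqref{eq:exchange} bounds $\int\chi_+e_++\chi_-e_-$. For a bump function $g(t)$, the form $g\,d\theta_\pm\wedge\eta_\pm$ is closed, so its pairing with $\Theta$ is topological and bounded. The bounds on the masses and on $\int(n_++n_-)$ follow. The argument now applies to every cut.
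\end{proof}

Call a cut \emph{regular} if the integral of $n_++n_-$ over $|t-\tau|\le3$ tends to zero. By Proposition \ref{prop:exchange}, any sequence of intervals in the neck with length tending to infinity contains a regular cut.

\begin{lem}\label{lem:slab}
At a regular cut, eventually $P_n=0$ and $A_n$ is smooth on $|t-\tau|\le2$. There a subsequence converges smoothly, modulo gauge, to the pull-back of a point of $\cM$.
\end{lem}

\begin{proof}
By \eqref{eq:alg}, also $n(\partial_t)\to0$. Apply Lemma \ref{lem:compact} to the three translations. The limit $\Theta$ is pulled back from a measure on $S$ of mass $\Delta(E)\cdot S=8$, and $\Xi$ is pulled back from a finite set. The limit connection restricts to an ASD connection on $S$ minus that set, with $w_2=c\bmod2$ and energy at most $8$. It extends over $S$ by Uhlenbeck's theorem \cite{U82}. By Proposition \ref{prop:M} its energy is exactly $8$. So no mass is lost and $\Xi=\emptyset$. The holonomy around $T^2$ lies in the stabiliser, which is trivial.
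\end{proof}

\subsection{Quantisation of the exchange}

\begin{prop}\label{prop:quant}
For every regular cut, $x_+\to0$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:slab}, a change of size $o(1)$ makes $A_n$ a pull-back from $S$ near $t=\tau$. Lift it over $\{t\le\tau\}$ to a $\mathrm U(2)$-connection whose determinant is pulled back from $V_+$. Near $t=\tau$ the lift has holonomy $\pm1$ around the $\theta_+$-circle. Twisting by a flat line bundle pulled back from that circle, we make it $+1$. The connection then extends, as a pull-back from $S^1_{\theta_-}\times S$, over the cap of the closed manifold
\[
X'=\{t\le\tau\}\cup\bigl(D^2\times S^1_{\theta_-}\times S\bigr).
\]
We obtain a closed current $\Theta'$ on $X'$. Let $\varpi:X'\to V_+$ be the projection, and put
\[
m(\gamma)=[\Theta']\cdot\varpi^*\gamma,\qquad\gamma\in H^3(V_+,\R).
\]
A $4$-form pulled back from $S$ has zero product with the limit of $\Omega_+$. Also $\im\Omega_+=-\partial_{\theta_+}\hook\psi$. So \eqref{eq:alg} gives
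\[
m(\re\Omega_+)=x_++o(1),\qquad m(\im\Omega_+)=o(1).
\]

We claim that $m(\gamma)\in4\Z$ for integral $\gamma$. The class $c_1$ of the lift is pulled back from $V_+$, so $c_1^2\cdot\varpi^*\gamma=0$. It is therefore enough to see that $\frac14([\Theta']+c_1^2)$ has integer periods. Represent an integral $4$-cycle by a map from a closed oriented $4$-manifold, and include this map in a submersive family. Almost every member of the family meets the singular set in finitely many points, pulls back $A_n$ to a connection with $L^2$ curvature, and slices $P_n$ in an integer $0$-chain. The period is the degree of this chain plus the integral of the second Chern form. That integral is an integer, by Uhlenbeck's theorem on connections with $L^2$ curvature and point singularities \cite{U85}. This proves the claim.

If $\gamma$ restricts to zero on $S^1_{\theta_-}\times S$, it has a compactly supported representative, and then $m(\gamma)=\int_X\Delta(A^0)\wedge\gamma=0$. So $m(\gamma)$ depends only on the restriction of $\gamma$.

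Now $\frac12(\re\Omega_++\im\Omega_+)$ restricts to $d\theta_-\wedge\frac12(\omega_J+\omega_K)$. The class $\frac12[\omega_J+\omega_K]$ is integral by Lemma \ref{lem:periods}, and it is orthogonal to the image of $H^2(Z_+)$. Since $H^4(Z_+,\Z)$ is torsion-free, the exact sequence
\[
H^3(V_+,\Z)\to H^2(S,\Z)\to H^4(Z_+,\Z)
\]
provides an integral class on $V_+$ with the same restriction. Hence $x_+\in8\Z+o(1)$. But $-o(1)\le x_+\le22/3+o(1)$.
\end{proof}

\subsection{Exponential decay}

The next lemma is the usual argument near a Morse--Bott critical manifold; compare \cite[Chapter 4]{D02}.

\begin{lem}\label{lem:decay}
Fix $\rho_0$ large. Let $A$ be a smooth instanton on the region $\rho\ge\rho_0$ of $X$ or of $X_\pm$, with $\int(n_++n_-)\le C$. Suppose that on every unit slab it is sufficiently $C^2$-close, modulo gauge, to the pull-back of a point of $\cM$. Then there are $B\in\cM$ and a gauge in which $A-B=O(e^{-\lambda\rho})$ on $\rho\ge\rho_0+1$, with all derivatives and uniformly in $T$.
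\end{lem}

\begin{proof}
Let $\epsilon(t)$ be the integral of the density of $n_++n_-+n(\partial_t)$ over $\{t\}\times N$. For $B\in\cM$, consider on $N$ the operator which sends a $1$-form $a$ to $d_B^*a$, the contractions $\partial_{\theta_\pm}\hook d_Ba$, and the self-dual part of $d_Ba|_S$. Its symbol is injective. By Fourier expansion on $T^2$ and irreducibility, its kernel is $T_B\cM$. The corresponding components of $F_A$ are controlled by $\epsilon(t)$, by the instanton equation. As $\cM$ is a compact manifold, each slice of $A$ is therefore gauge equivalent to $B_t+a$, with $B_t\in\cM$ and
\begin{equation}\label{eq:MB}
\|a\|_{W^{1,2}}^2\le C\bigl(\epsilon(t)+e^{-\lambda\rho}\bigr).
\end{equation}

Let $\mathrm{cs}(t)$ be the integral over $N$ of the Chern--Simons form of $B_t+a$ relative to $B_t$, wedged with $d\theta_+\wedge\omega_I+d\theta_-\wedge\omega_J$. Since $F_B\wedge\omega_I=F_B\wedge\omega_J=0$ on $\cM$, it is unchanged by small moves of $B_t$, and it has no term linear in $a$. So $|\mathrm{cs}(t)|$ is also bounded by the right side of \eqref{eq:MB}.

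For the structure \eqref{eq:neck}, summing \eqref{eq:alg} over the three translations gives
\[
n_++n_-+n(\partial_t)=\Delta(A)\wedge(d\theta_+\wedge\omega_I+d\theta_-\wedge\omega_J-dt\wedge\omega_K).
\]
The last term integrates to zero on each slice, because the bundle is pulled back from $S$. Put $I(r)=\int_{\rho\ge r}\epsilon\,dt$. Stokes' theorem now gives $I\le-CI'+Ce^{-\lambda r}$. On $X_\pm$ there is no term from infinity, since $\epsilon\to0$ along a sequence. So $I$ decays exponentially.

Elliptic regularity bounds all derivatives of the curvature. By interpolation, $\partial_t\hook F_A$ decays exponentially with all derivatives. We conclude by integrating in temporal gauge from the middle slice, or from infinity, and using \eqref{eq:MB} there.
\end{proof}

\subsection{The limits over the two halves}

By Lemma \ref{lem:compact} we obtain limits $(A,\Theta,\Xi)$ over each $X_\pm$.

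\begin{prop}\label{prop:limit}
Fix a sign, and suppose that $x_\pm\to0$ for some regular cut. Then the limit $A$ over $X_\pm$ is the pull-back of a projectively Hermitian Yang--Mills connection on a reflexive sheaf $\cE$ over $Z_\pm$. This sheaf is asymptotic to a point of $\cM$, and $c_1(\cE)\equiv c_1(E_\pm)$ modulo $2$ and $S$. Moreover $\Theta=\Delta(A)+\nu$, where $\nu$ is a closed positive $(2,2)$-current with compact support in $V_\pm$, and
\begin{equation}\label{eq:fatou}
|S^1_{\theta_\pm}|\;[\omega_\pm-\eta_\pm]\cdot\bigl(\Delta(\cE)+[\nu]-\Delta(E_\pm)\bigr)\le-\limsup x_\mp\le0 .
\end{equation}
Here $|S^1_{\theta_\pm}|$ is the length of the circle.
\end{prop}

\begin{proof}
By \eqref{eq:x} and Lemma \ref{lem:compact}, $\Theta$ and $\Xi$ are pulled back from $V_\pm$, and $\partial_{\theta_\pm}\hook F_A=0$. The limit of $n_++n_-$ has finite mass on the end. So Lemma \ref{lem:slab} and a diagonal argument show that $\Xi$ is compact and that Lemma \ref{lem:decay} applies to $A$. Thus $A$ converges exponentially to some $B\in\cM$. Its holonomy around the $\theta_\pm$-circle is parallel and tends to the identity, so it is trivial. Hence $A$ is pulled back from a Hermitian Yang--Mills connection on $V_\pm\setminus\Xi$.

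Lift $A$ to $\mathrm U(2)$, using a Chern connection on $\det E_\pm\to Z_\pm$. The limiting holonomy around the circle in the end of $V_\pm$ is $\pm1$. We make it $+1$ by twisting with a Hermitian line bundle pulled back from $\C$. The theorem of Bando and Siu \cite[Theorem 2]{BS} extends a holomorphic bundle with $L^2$ curvature, as a reflexive sheaf, across a closed set of finite Hausdorff measure in real codimension $4$. It also shows that $A$ is smooth wherever the sheaf is locally free, that is, outside a finite set.

To extend across $S$, take holomorphic coordinates $(z,y)$ with $S=\{z=0\}$. In the gauge of Lemma \ref{lem:decay}, the $d\bar y$-coefficients of $\bar\partial_A$ are bounded. The $d\bar z$-coefficient $a_{\bar z}$ is $O(|z|^{\lambda'-1})$ for some $\lambda'>0$, so it lies in $L^p$ for some $p>2$. The same holds for all $y$-derivatives. On a small disc the Cauchy transform solves $\partial_{\bar z}g=-a_{\bar z}g$, with $g$ invertible, continuous, and smooth in $y$. In the frame $g$ the $d\bar y$-coefficients are bounded and, by integrability, holomorphic in $z$. So they extend smoothly across $z=0$. This defines $\cE$ near $S$, with holomorphic frames that are continuous in the original gauge, and $\cE|_S$ corresponds to $B$. Its determinant agrees with $\det E_\pm$ on $V_\pm$.

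The form $\Delta(A)$ is locally integrable and closed outside a finite set. It is therefore a closed current, because a flat $1$-chain with finite support vanishes \cite[4.1.20]{Fed}. It represents $\Delta(\cE)$, since removing points does not change $H^4(Z_\pm)$. Hence $\nu=\Theta-\Delta(A)$ is a closed $2$-dimensional current of finite mass, supported on a set of finite $\mathcal H^2$-measure. Such a current is rectifiable, with real multiplicities \cite[\S8]{AK}. It has type $(2,2)$, because the instanton equation bounds $F^{0,2}$ by $\partial_{\theta_\pm}\hook F$. So its tangent planes are complex lines. The multiplicities are non-negative, since $\nu\wedge\omega_\pm=\mu-|F_A|^2\ge0$.

Finally, $e_\pm\ge0$ up to an error $o(1)$. So the limit of $e_\pm$ over $X_\pm$ has mass at most $\liminf\int\chi_\pm e_\pm$. That mass is $|S^1_{\theta_\pm}|\,[\omega_\pm-\eta_\pm]\cdot(\Delta(\cE)+[\nu])$, and \eqref{eq:exchange} gives \eqref{eq:fatou}.
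\end{proof}

The class in brackets in \eqref{eq:fatou} has zero intersection with $S$. We may therefore replace $[\omega_\pm-\eta_\pm]$ by a positive multiple of $\kappa_s$, respectively by $k-\varepsilon R$.

\begin{prop}\label{prop:converge}
If $s=-s_0$, there is no sequence $(A_n,P_n)$ as above. If $s=s_0$, then along a subsequence $P_n=0$ and $A_n$ is smooth. Modulo gauge, $A_n$ converges locally smoothly over $X_\pm$ to a Hermitian Yang--Mills connection on $E_\pm$. On the neck $A_n=B_n+O(e^{-\lambda\rho})$, with $B_n\to p_0$ in $\cM$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:quant}, Proposition \ref{prop:limit} applies over $X_+$, for every regular cut. If $s=-s_0$, then \eqref{eq:fatou} contradicts Proposition \ref{prop:minplus}. If $s=s_0$, the same two statements show that $\nu=0$, that $\cE$ is a twist of some $E_{+,p}$, and that $x_-\to0$ for every regular cut.

So Proposition \ref{prop:limit} also applies over $X_-$. Put $\Delta'=\Delta(\cE)+[\nu]-\Delta(E_-)$. The divisor $R$ is compact in $V_-$, and $\Theta_n$ is cohomologous to $\Delta(A^0)$, so $R\cdot\Delta'=0$. Then \eqref{eq:fatou} reads $k\cdot\Delta'\le0$. Since $k$ is nef, Proposition \ref{prop:minminus} gives $k\cdot\Delta(\cE)=4$, and then
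\[
(k-\varepsilon R)\cdot\bigl(\Delta(\cE)-\Delta(E_-)\bigr)\ge0 .
\]
Using \eqref{eq:fatou} again, we find that $\nu=0$ and that $\cE$ is a twist of some $E_{-,p'}$. On both halves the limit $\mu$ is now smooth, so $\Xi=\emptyset$.

Any cut lies between two regular cuts at distance tending to infinity. We have $x_-\to0$ for the left one and $x_+\to0$ for the right one. By \eqref{eq:x}, every cut is therefore regular. So Lemma \ref{lem:slab} shows that, for some $\rho_0$ and all large $n$, the region $\rho\ge\rho_0$ is free of singularities and Lemma \ref{lem:decay} applies to $A_n$. It follows that $p=\lim B_n=p'$. This point lies in $\Gamma_9\cap\Sigma=\{p_0\}$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We take $\phi_s=\phi_{s,T}$ with $T$ large. Section \ref{sec:tcs} and Lemma \ref{lem:irred} give the assertions about $X$, $E$ and the path. Part (ii) follows from Proposition \ref{prop:converge}. It remains to prove (i), so let $s=s_0$. Existence is an instance of the gluing theorem of \cite{SW}. We carry out the gluing in a norm which also gives uniqueness.

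Let $B$ be the ASD connection $p_0$, and let $H^1_B=T_{p_0}\cM$. Since $E_\pm|_S$ is stable, $E_\pm|_{V_\pm}$ carries a projectively Hermitian Yang--Mills connection $A_\pm$ which converges exponentially to $B$ \cite{SE,JW}. This is the limit in Proposition \ref{prop:converge}. Indeed, if the two Hermitian metrics differ by an endomorphism $g$, normalised by $\det g=1$, then $\operatorname{tr}g-2$ is non-negative and subharmonic, and tends to zero at infinity.

We use two facts from the linear theory of \cite[\S\S3--4]{SW}. First, on $\R\times N$ the operator $L_B$ is $\partial_t-\mathbb D$ up to a bundle isomorphism, where $\mathbb D$ is self-adjoint and elliptic with kernel $H^1_B$. Second, a bounded solution of $L_{A_\pm}a=0$ on $X_\pm$ converges exponentially to an element of $H^1_B$ which lies in the image of $H^1(\Endr_0E_\pm)$, and for an inelastic bundle the solution is determined by its limit. By Lemmas \ref{lem:defplus}, \ref{lem:defminus} and \ref{lem:lines}(v), we obtain:
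\begin{equation}\label{eq:transv}
\text{two bounded solutions, on $X_+$ and on $X_-$, with the same limit are both zero.}
\end{equation}

Let $A^T$ be the connection on $E$ obtained by cutting off $A_\pm-B$ at $t=T$. Fix $\lambda_1>0$ smaller than all the decay rates above, and smaller than the spectral gaps of $\mathbb D$ and of $(d_B^*d_B)^{1/2}$ on $N$. Write $\|a\|_j$ for the $C^{j,1/2}$-norm with weight $e^{\lambda_1\rho}$. Let $\chi$ be a cut-off function supported in the neck, equal to $1$ for $\rho\ge1$. Every element of $(\Omega^0\oplus\Omega^1)(X,\mathfrak{su}(E))$ can be written uniquely as $\chi b+a$, with $b\in H^1_B$ and $a|_{t=T}\perp H^1_B$.

\begin{lem}\label{lem:linear}
For large $T$, with $C$ independent of $T$,
\[
|b|+\|a\|_1\le C\|L_{A^T}(\chi b+a)\|_0,\qquad\|\xi\|_2\le C\|d_{A^T}^*d_{A^T}\xi\|_0 .
\]
\end{lem}

\begin{proof}
Suppose the first estimate fails along a sequence $T\to\infty$, normalised by $|b|+\|a\|_1=1$. The limits over $X_\pm$ are bounded solutions, both asymptotic to $\lim b$. By \eqref{eq:transv}, $b\to0$ and $a\to0$ on compact subsets of $X_\pm$. Since $\|L_{A^T}(\chi b)\|_0\le C|b|$, we get $\|L_{A^T}a\|_0\to0$. By Schauder estimates, $e^{\lambda_1\rho}|a|$ is bounded below at some points with $\rho\to\infty$.

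Translating and rescaling there, we obtain a non-zero solution of $L_Ba=0$ on $\R\times N$. If the points move away from the middle of the neck, it is bounded by a multiple of $e^{\lambda_1t}$ or of $e^{-\lambda_1t}$. Expansion in eigenfunctions of $\mathbb D$ shows that it vanishes. Otherwise it is $O(e^{\lambda_1|t|})$, hence a constant element of $H^1_B$. It is also orthogonal to $H^1_B$ on one slice, so again it vanishes. This is a contradiction.

The second estimate is proved in the same way, with no kernel to consider because $B$ is irreducible.
\end{proof}

Parametrise $\cM$ near $B$ by ASD connections $B(b)=B+b+O(|b|^2)$ in Coulomb gauge relative to $B$. Put $A=A^T+\chi\,(B(b)-B)+a$, with $a$ a $1$-form as above, and
\[
\Phi(b,\xi,a)=\bigl(d_{A^T}^*(A-A^T),\ d_A\xi+*(F_A\wedge\psi)\bigr).
\]
Then $\|\Phi(0)\|_0\to0$, and $d\Phi_0$ is the operator of Lemma \ref{lem:linear}. It has index zero, so it is invertible with a uniform bound. The second derivative of $\Phi$ is uniformly bounded near $0$. This is clear for terms containing $a$ or $\xi$. The terms containing only $b$ are $O(e^{-\lambda\rho})$, because each $B(b)$ is an instanton in Coulomb gauge for \eqref{eq:neck}.

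By the inverse function theorem, there is $r>0$ such that, for all large $T$, the map $\Phi$ has exactly one zero in the ball of radius $r$, and this zero is non-degenerate. At a zero, the Bianchi identity gives $d_A^*d_A\xi=0$, so $\xi=0$. We obtain an irreducible unobstructed instanton on $E$.

Suppose there were a different ideal instanton for a sequence $T_n\to\infty$, and apply Proposition \ref{prop:converge}. It provides gauges on the neck and on compact subsets of $X_\pm$. Two gauges in which $A_\pm$ converges exponentially to $B$ differ by a transformation converging exponentially to the identity, since $B$ has trivial stabiliser. So these gauges can be patched far out along the two ends. Because $\lambda_1$ is smaller than the rate of decay on the neck, we obtain
\[
A_n=A^{T_n}+\chi\,(B(b_n)-B)+a_n,\qquad|b_n|+\|a_n\|_1\to0 .
\]
By the second estimate in Lemma \ref{lem:linear}, a further gauge transformation $\exp\xi_n$, with $\|\xi_n\|_2\to0$, puts $A_n$ in Coulomb gauge relative to $A^{T_n}$. For large $n$ it is then the zero of $\Phi$ found above. This contradiction proves (i), and completes the proof of Theorem \ref{thm:main}.\qed

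\begin{thebibliography}{99}\small

\bibitem{AK} L. Ambrosio and B. Kirchheim, \emph{Currents in metric spaces}, Acta Math. 185 (2000).

\bibitem{Arr} E. Arrondo, \emph{A home-made Hartshorne--Serre correspondence}, Rev. Mat. Complut. 20 (2007).

\bibitem{BS} S. Bando and Y.-T. Siu, \emph{Stable sheaves and Einstein--Hermitian metrics}, in Geometry and Analysis on Complex Manifolds, World Scientific, 1994.

\bibitem{Bl} Z. B\l ocki, \emph{On uniform estimate in Calabi--Yau theorem}, Sci. China Ser. A 48 (2005).

\bibitem{CHNP1} A. Corti, M. Haskins, J. Nordstr\"om and T. Pacini, \emph{Asymptotically cylindrical Calabi--Yau 3-folds from weak Fano 3-folds}, Geom. Topol. 17 (2013).

\bibitem{CHNP2} A. Corti, M. Haskins, J. Nordstr\"om and T. Pacini, \emph{$\G$-manifolds and associative submanifolds via semi-Fano 3-folds}, Duke Math. J. 164 (2015).

\bibitem{DW} A. Doan and T. Walpuski, \emph{On counting associative submanifolds and Seiberg--Witten monopoles}, arXiv:1712.08383.

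\bibitem{D87} S. Donaldson, \emph{Irrationality and the $h$-cobordism conjecture}, J. Differential Geom. 26 (1987).

\bibitem{D02} S. Donaldson, \emph{Floer Homology Groups in Yang--Mills Theory}, Cambridge Univ. Press, 2002.

\bibitem{DK} S. Donaldson and P. Kronheimer, \emph{The Geometry of Four-Manifolds}, Oxford Univ. Press, 1990.

\bibitem{DS} S. Donaldson and E. Segal, \emph{Gauge theory in higher dimensions, II}, Surv. Differ. Geom. 16 (2011).

\bibitem{DT} S. Donaldson and R. Thomas, \emph{Gauge theory in higher dimensions}, in The Geometric Universe, Oxford Univ. Press, 1998.

\bibitem{Fed} H. Federer, \emph{Geometric Measure Theory}, Springer, 1969.

\bibitem{HHN} M. Haskins, H.-J. Hein and J. Nordstr\"om, \emph{Asymptotically cylindrical Calabi--Yau manifolds}, J. Differential Geom. 101 (2015).

\bibitem{Hay} A. Haydys, \emph{$\G$ instantons and the Seiberg--Witten monopoles}, arXiv:1703.06329.

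\bibitem{HW} A. Haydys and T. Walpuski, \emph{A compactness theorem for the Seiberg--Witten equation with multiple spinors in dimension three}, Geom. Funct. Anal. 25 (2015).

\bibitem{JW} A. Jacob and T. Walpuski, \emph{Hermitian Yang--Mills metrics on reflexive sheaves over asymptotically cylindrical K\"ahler manifolds}, Comm. Partial Differential Equations 43 (2018).

\bibitem{J00} D. Joyce, \emph{Compact Manifolds with Special Holonomy}, Oxford Univ. Press, 2000.

\bibitem{J18} D. Joyce, \emph{Conjectures on counting associative 3-folds in $\G$-manifolds}, arXiv:1610.09836.

\bibitem{Kov} A. Kovalev, \emph{Twisted connected sums and special Riemannian holonomy}, J. Reine Angew. Math. 565 (2003).

\bibitem{KL} A. Kovalev and N.-H. Lee, \emph{K3 surfaces with non-symplectic involution and compact irreducible $\G$-manifolds}, Math. Proc. Cambridge Philos. Soc. 151 (2011).

\bibitem{MNS} G. Menet, J. Nordstr\"om and H. S\'a Earp, \emph{Construction of $\G$-instantons via twisted connected sums}, arXiv:1510.03836.

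\bibitem{Nor} J. Nordstr\"om, \emph{Deformations of glued $\G$-manifolds}, Comm. Anal. Geom. 17 (2009).

\bibitem{Pham} F. Pham, \emph{Formules de Picard--Lefschetz g\'en\'eralis\'ees et ramification des int\'egrales}, Bull. Soc. Math. France 93 (1965).

\bibitem{Price} P. Price, \emph{A monotonicity formula for Yang--Mills fields}, Manuscripta Math. 43 (1983).

\bibitem{SE} H. S\'a Earp, \emph{$\G$-instantons over asymptotically cylindrical manifolds}, Geom. Topol. 19 (2015).

\bibitem{SW} H. S\'a Earp and T. Walpuski, \emph{$\G$-instantons over twisted connected sums}, Geom. Topol. 19 (2015).

\bibitem{Sav} O. Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations 32 (2007).

\bibitem{TT} T. Tao and G. Tian, \emph{A singularity removal theorem for Yang--Mills fields in higher dimensions}, J. Amer. Math. Soc. 17 (2004).

\bibitem{Tian} G. Tian, \emph{Gauge theory and calibrated geometry, I}, Ann. of Math. 151 (2000).

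\bibitem{U82} K. Uhlenbeck, \emph{Removable singularities in Yang--Mills fields}, Comm. Math. Phys. 83 (1982).

\bibitem{U85} K. Uhlenbeck, \emph{The Chern classes of Sobolev connections}, Comm. Math. Phys. 101 (1985).

\bibitem{W13} T. Walpuski, \emph{$\G$-instantons on generalised Kummer constructions}, Geom. Topol. 17 (2013).

\bibitem{W16} T. Walpuski, \emph{$\G$-instantons over twisted connected sums: an example}, Math. Res. Lett. 23 (2016).

\bibitem{W17} T. Walpuski, \emph{$\G$-instantons, associative submanifolds and Fueter sections}, Comm. Anal. Geom. 25 (2017).

\bibitem{Wang} Y. Wang, \emph{Moduli spaces of $\G$ and $\mathrm{Spin}(7)$-instantons on product manifolds}, arXiv:1803.05899.

\end{thebibliography}

\end{document}
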